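\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}

\newcommand{\tk}{\mathbf{k}}
\newcommand{\bZ}{\mathbb{Z}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\LC}{\mathfrak{C}}
\newcommand{\Lb}{\mathfrak{b}}
\newcommand{\Lg}{\mathfrak{g}}
\newcommand{\Lm}{\mathfrak{m}}
\newcommand{\Ln}{\mathfrak{n}}
\newcommand{\Lt}{\mathfrak{t}}
\newcommand{\bV}{\mathbf{V}}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\CH}{CH}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\pf}{pf}
\newcommand{\St}{\mathrm{St}}
\newcommand{\claim}[2]{\par\smallskip\noindent\quad(#1) {\em #2}\par\smallskip}

\begin{document}

\title[The nilpotent cone in arbitrary characteristic]{The nilpotent cone of a reductive Lie algebra and of its dual in arbitrary characteristic}
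\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $\cN$ be the cone of nilpotent elements in the Lie algebra of a connected reductive group, or in the dual of this Lie algebra. Kostant proved that in characteristic zero $\cN$ is a normal complete intersection. We prove this for every group in every characteristic and determine the degrees of the equations. At torsion primes the equations need not be invariants, the Springer map is inseparable, and a smooth stack takes the place of the adjoint quotient. We also show that the cotangent bundle of the flag variety is Frobenius split only in good characteristic.
\end{abstract}

\maketitle

\section{Introduction}
Let $G$ be a connected reductive group, with Lie algebra $\Lg$, over an algebraically closed field $\tk$ whose characteristic $p$ is arbitrary. An element of $\Lg$ is nilpotent if it is tangent to the unipotent radical of a Borel subgroup. Following \cite{KW}, an element of $\Lg^*$ is nilpotent if it vanishes on the Lie algebra of a Borel subgroup. These elements form closed subvarieties $\cN_\Lg$ and $\cN_{\Lg^*}$, to which we give the reduced structure. By work of Lusztig \cite{Lu}, Xue \cite{X} and Clarke and Premet \cite{CP} (see also \cite{P}), both varieties are unions of pieces whose indexing set and point counts do not depend on $p$. We ask here how much of the geometry of the whole variety is independent of $p$.

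For $p=0$, Kostant \cite{Ko} proved that $\cN_\Lg$ is a normal complete intersection, that the adjoint quotient map is flat with normal fibres, and that this map is smooth exactly at the regular elements. Veldkamp \cite{V} and Demazure \cite{D} extended these results under restrictions on $p$, see \cite[\S\S7--8]{J2}. For further results at small primes see \cite{CR,BC} for $\Lg$ and \cite{KW,Ma} for $\Lg^*$. The usual proof rests on invariant polynomials with independent differentials, and at torsion primes these need not exist. To our knowledge the normality of $\cN_\Lg$ has remained open at such primes, for instance in type $E_8$ with $p=2,3,5$.

We prove that $\cN_\Lg$ and $\cN_{\Lg^*}$ are always normal complete intersections. What changes with $p$ is the set of degrees of the equations. For $E_8$ and $p=5$, for example, the equation of degree $30$ is replaced by one of degree $6$. The change is governed by the Chow ring of $G$ in the case of $\Lg$, and by that of the Langlands dual group in the case of $\Lg^*$. The other two results of Kostant also hold for all $p$, once the adjoint quotient is replaced by a suitable smooth stack. Finally, Kumar, Lauritzen and Thomsen \cite{KLT} proved that the cotangent bundle of the flag variety is Frobenius split when $p$ is a good prime. We prove the converse.

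Section 2 contains the statements. Section 3 studies the functions on the Grothendieck--Springer space; its key point is the weight argument in \ref{ssec-key}. The results on $\cN_\Lg$ and $\cN_{\Lg^*}$ are deduced in section 4, with no case by case analysis. Frobenius splitting is treated in section 5. Section 6 gives examples, among them explicit equations for $\mathfrak{so}(2N+1)^*$ when $p=2$.

Several ingredients come from earlier work. The Koszul complex in \ref{ssec-free} is used as in Hesselink's paper \cite{H}. In characteristic zero, the zero scheme of a regular nilpotent element on the flag variety is known to be the spectrum of the cohomology ring \cite{AC}. The degrees that we find are those which Kac \cite{Ka} introduced, on the basis of his work with Peterson, to compute the cohomology of compact Lie groups. Our groupoid is dual to the nil Hecke ring of Kostant and Kumar \cite{KK}; for the relation of that ring to descent in characteristic zero see \cite{Lo}. The use of the Steinberg module in \ref{ssec-st} is suggested by \cite{KLT}.

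\section{Preliminaries and statement of the main theorems}

\subsection{}\label{ssec-not}
Fix a maximal torus $T$ in a Borel subgroup $B$ with unipotent radical $U$, and let $\Lt,\Lb,\Ln$ be their Lie algebras. The roots in $\Ln$ are called positive. Let $\nu$ be their number and $\rho$ half their sum. Let $W$ be the Weyl group, $\ell$ its length function and $\cB=G/B$. For a simple root $\alpha$, let $P_\alpha\supset B$ be the corresponding minimal parabolic subgroup. We write $\tk[Z]=H^0(Z,\cO_Z)$ for any $\tk$-scheme $Z$.

We say that a finite dimensional rational $G$-module $V$ is {\em of adjoint type} if its nonzero weights are the roots, each with multiplicity one. Both $\Lg$ and $\Lg^*$ are of adjoint type. Fix such a module $V$. Let $V_i$ be the sum of its weight spaces of height $i$ and let $V_{\geq i}=\oplus_{j\geq i}V_j$. The spaces $V_{\geq i}$ are $B$-stable and $U$ acts trivially on $V_{\geq i}/V_{\geq i+1}$. Put $r=\dim V_0$ and
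$$Y=G\times^BV_{\geq0},\qquad \pi:Y\to V,\ [g,x]\mapsto gx,\qquad \tau:Y\to V_0,\ [g,x]\mapsto x_0,$$
where $x_i$ denotes the component of $x$ in $V_i$. Then $Y$ is smooth and irreducible of dimension $\dim V=2\nu+r$, the map $\pi$ is proper and $\tau$ is smooth. For $v\in V_0$ put
$$Y_v=\tau^{-1}(v),\qquad \cN_v=\pi(Y_v),\qquad X=\Spec\tk[Y],\qquad X_v=\Spec\tk[Y_v].$$
We regard $\cN_v$ as a reduced closed subvariety of $V$; it is irreducible. We write $\cN=\cN_0$. For $V=\Lg$ we have $\cN=\cN_\Lg$ and $Y_0=G\times^B\Ln$. For $V=\Lg^*$ we have $\cN=\cN_{\Lg^*}$ and $Y_0=T^*\cB$.

A normal Cohen--Macaulay variety $Z$ has {\em pseudo-rational singularities} if $f_*\omega_{Z'}=\omega_Z$ for every proper birational map $f:Z'\to Z$ with $Z'$ normal. Smooth varieties have this property (see \cite{LT}).

\begin{theorem}\label{thm1}
Let $V$ be of adjoint type.

{\rm(i)} The variety $\cN$ is normal, of codimension $r$ in $V$, and its ideal is generated by $r$ homogeneous polynomials.

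{\rm(ii)} The varieties $\cN_v$ are the reduced fibres of $V\to\Spec\tk[V]^G$. Each is a normal local complete intersection of codimension $r$ with pseudo-rational singularities.

{\rm(iii)} We have $H^i(Y_v,\cO)=0$ for $i>0$, and $X_v\to\cN_v$ is a torsor under a finite group scheme $\Gamma_v$. The group scheme $\Gamma=\Gamma_0$ is infinitesimal, and the Springer map $Y_0\to\cN$ is generically purely inseparable of degree $|\Gamma|=\dim\tk[\Gamma]$.
\end{theorem}

The groups $\Gamma_v$ are the stabilizers of a stack, which is the substitute for $\Spec\tk[V]^G$ mentioned in the introduction.

\begin{theorem}\label{thm2}
Let $V$ be of adjoint type. There are a groupoid scheme $s,t:\cH\rightrightarrows V_0$, with $s,t$ finite and flat of degree $|W|$ and with stabilizers $\Gamma_v$, and a $G$-invariant morphism $\chi:V\to\LC=[V_0/\cH]$ with the following properties.

{\rm(i)} The stack $\LC$ is smooth and $V\times_\LC V_0=X$. The morphism $\chi$ is faithfully flat, and its fibres are the normal varieties $X_v$.

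{\rm(ii)} The morphism $\chi$ is smooth at $x$ if and only if $\pi^{-1}(x)$ is finite.

{\rm(iii)} We have $H^i(\LC,\cO)\cong H^i(G,\tk[V])$ for all $i$. If $\Gamma$ is trivial, then $\LC=\Spec\tk[V]^G$ is an affine space.
\end{theorem}

\subsection{}\label{ssec-top}
In this subsection $V$ is $\Lg$ or $\Lg^*$. Let $G'$ be the complex reductive group with the root datum of $G$ if $V=\Lg$, and with the dual root datum if $V=\Lg^*$. Let $T'$ be a maximal torus of $G'$ and $\cB'$ the flag variety of $G'$. A root $\alpha$ of $G$ gives a root $\alpha'$ of $G'$, namely $\alpha$ in the first case and $\alpha^\vee$ in the second.

Let $P_\bZ$ be the symmetric algebra of the character lattice of $T'$. Then $\tk[V_0]=P_\bZ\otimes\tk$. The operators $\partial_\alpha=(1-s_\alpha)/\alpha'$ of $P_\bZ$ induce operators on $\tk[V_0]$. First Chern classes give a homomorphism $\tk[V_0]\to H^*(\cB',\tk)$; let $J$ be its kernel. The quotient of $H^*(\cB',\tk)$ by the ideal generated by these Chern classes is $\CH^*(G')\otimes\tk$, where $\CH^*$ denotes the Chow ring. This quotient is $\tk$ if and only if $p$ is not a torsion prime of $G'$ (see \cite{G,D,Ka}).

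\begin{theorem}\label{thm3}
Let $V$ be $\Lg$ or $\Lg^*$.

{\rm(i)} There are isomorphisms of algebras
$$\tk[\cH]\cong H^*_{T'}(\cB',\tk),\qquad\tk[\Gamma]\cong\CH^*(G')\otimes\tk.$$

{\rm(ii)} Restriction to $V_0$ maps the ideal of $\cN$ onto $J$. Homogeneous elements of the ideal of $\cN$ generate it if and only if their restrictions generate $J$.

{\rm(iii)} Restriction to $V_0$ identifies $\tk[V]^G$ with the common kernel of the operators $\partial_\alpha$, $\alpha$ simple.

{\rm(iv)} Let $G^\vee$ be the group over $\tk$ dual to $G$, with Lie algebra $\Lg^\vee$. The stacks $\LC$ attached to $(G,\Lg^*)$ and to $(G^\vee,\Lg^\vee)$ are isomorphic. In particular $H^*(G,\tk[\Lg^*])\cong H^*(G^\vee,\tk[\Lg^\vee])$.
\end{theorem}

Part (iii) is a form of the Chevalley restriction theorem. It is known in most cases (see \cite{KW,CR}) and is included because we use it in \ref{ssec-st}.

\subsection{}
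Suppose that $p>0$ and let $F$ denote the absolute Frobenius map. A variety $Z$ is {\em Frobenius split} if $\cO_Z\to F_*\cO_Z$ has an $\cO_Z$-linear left inverse.

\begin{theorem}\label{thm4}
For $p>0$ the following are equivalent: {\rm(i)} $p$ is good for $G$; {\rm(ii)} $T^*\cB$ is Frobenius split; {\rm(iii)} $G\times^B\Ln$ is Frobenius split.
\end{theorem}

That (i) implies (ii) and (iii) is the main result of \cite{KLT}.

\section{The algebra $\tk[Y]$}
In this section $V$ is any module of adjoint type. We write
$$S=\tk[V],\qquad P=\tk[V_0],\qquad A=\tk[Y].$$
These algebras are graded by the scalar action on $V$, and $A$ is an algebra over $S$ and over $P$. The map $X\to V_0$ is again denoted by $\tau$.

\subsection{}\label{ssec-bott}
For $\lambda$ in the root lattice, let $\cL(\lambda)$ be the homogeneous line bundle on $\cB$ whose fibre at $B$ has weight $-\lambda$. Let $\Pi$ be the convex hull of $W\rho$, and assume that $\lambda+\rho\in\Pi$. We need the following fact (compare \cite[II.6.18]{J1}).

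\claim{a}{If $\lambda+\rho\notin W\rho$, then $H^*(\cB,\cL(\lambda))=0$. If $\lambda+\rho=w\rho$, then $H^*(\cB,\cL(\lambda))$ is the trivial module $\tk$, placed in degree $\ell(w)$.}

Let $\lambda'+\rho$ be the dominant conjugate of $\lambda+\rho$. It lies in $\Pi$, so $\lambda'\leq0$. If $H^*(\cB,\cL(\lambda))\neq0$, the strong linkage principle \cite[II.6.13]{J1} gives a dominant weight $\mu\leq\lambda'$. This forces $\mu=\lambda'=0$, which proves the first assertion.

The second assertion is clear for $w=1$. Let $\lambda=w\rho-\rho$ and let $\alpha$ be a simple root with $\ell(s_\alpha w)>\ell(w)$, so that $n=\langle\lambda,\alpha^\vee\rangle\geq0$. Let $q:\cB\to G/P_\alpha$ be the projection. The only nonzero direct images of $\cL(s_\alpha w\rho-\rho)$ and $\cL(\lambda)$ are $R^1q_*\cL(s_\alpha w\rho-\rho)$ and $q_*\cL(\lambda)$. They are associated with a Weyl module and the corresponding dual Weyl module of the Levi quotient of $P_\alpha$. The canonical map between these modules is bijective on the extreme weight spaces. Hence its kernel and cokernel give bundles whose pullbacks to $\cB$ are filtered by line bundles $\cL(\lambda-j\alpha)$ with $0<j<n$. The points $\lambda-j\alpha+\rho$ lie strictly between $w\rho$ and $s_\alpha w\rho$, so these line bundles have no cohomology. Thus $H^{i+1}(\cB,\cL(s_\alpha w\rho-\rho))\cong H^i(\cB,\cL(\lambda))$ for all $i\in\bZ$, and (a) follows by induction.

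\subsection{}\label{ssec-free}
We show that

\claim{a}{$H^i(Y,\cO)=0$ for $i>0$, and $A$ is a free $S$-module with a basis $(a_w)_{w\in W}$ in which $a_w$ is $T$-invariant and homogeneous of degree $\ell(w)$.}

Let $\cE$ be the bundle on $\cB$ associated with $(V/V_{\geq0})^*$. Then $\Lambda^i\cE$ is filtered by the line bundles $\cL(-\sum_{\alpha\in\Psi}\alpha)$, where $\Psi$ runs over the sets of $i$ positive roots. The polytope $\Pi$ is the sum of the segments $[-\alpha/2,\alpha/2]$, $\alpha>0$. So $\rho-\sum_{\alpha\in\Psi}\alpha$ lies in $\Pi$, and it equals the vertex $w\rho$ exactly when $\Psi=\{\alpha>0\mid w^{-1}\alpha<0\}$. By \ref{ssec-bott}(a), $H^j(\cB,\Lambda^i\cE)=0$ for $j\neq i$, and $H^i(\cB,\Lambda^i\cE)$ is a trivial $T$-module whose dimension is the number of elements of length $i$ in $W$.

The subvariety $Y\subset\cB\times V$ has codimension $\nu$ and is the zero scheme of the tautological section of $\cE^*$. The Koszul resolution of $\cO_Y$ gives a spectral sequence of graded $G$-equivariant $S$-modules
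$$E_1^{-i,j}=H^j(\cB,\Lambda^i\cE)\otimes S(-i)\ \Longrightarrow\ H^{j-i}(Y,\cO).$$
All its nonzero terms have total degree $0$. Thus the higher cohomology vanishes, and $A$ has a filtration with quotients $H^i(\cB,\Lambda^i\cE)\otimes S(-i)$. Since $T$ is linearly reductive, bases of the spaces $H^i(\cB,\Lambda^i\cE)$ lift to homogeneous $T$-invariant elements of $A$. This proves (a).

In particular $X\to V$ is finite and flat of degree $|W|$. So $\pi$ is surjective, $Y\to X\to V$ is its Stein factorization, and $Y\to X$ is birational. Next we show that

\claim{b}{$\tau:X\to V_0$ is faithfully flat; its fibre at $v$ is $X_v$, which is a normal irreducible variety of dimension $2\nu$; and $H^i(Y_v,\cO)=0$ for $i>0$.}

Let $M$ be a $P$-module. As $Y$ is flat over $V_0$, the projection formula and (a) give $A\otimes^L_PM\cong R\Gamma(Y,\tau^*M)$. The left side has no cohomology in positive degrees and the right side has none in negative degrees. So both sit in degree $0$, and $A$ is flat over $P$. Now take for $M$ the residue field at $v$. We get $A\otimes_PM=\tk[Y_v]$, together with the vanishing statement. Since $Y_v$ is nonempty, smooth and irreducible, $\tk[Y_v]$ is a normal domain. The dimension is given by flatness, and (b) is proved.

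\subsection{}\label{ssec-key}
Put $\cH=V_0\times_VX$, the fibre product being taken along the inclusion $V_0\subset V$, and put $D=\tk[\cH]$. Let $s:\cH\to V_0$ be the first projection, which is finite and flat of degree $|W|$. Let $t:\cH\to V_0$ be the second projection followed by $\tau$.

\begin{proposition}\label{prop-key}
{\rm(i)} There is a $B$-equivariant isomorphism
$$V_{\geq0}\times_VX\cong V_{\geq0}\times_{V_0,s}\cH$$
over $V_{\geq0}$. Here $B$ acts trivially on $\cH$, and $V_{\geq0}\to V_0$ is the projection.

{\rm(ii)} There is a $G$-invariant morphism $h:X\times_VX\to\cH$ with $sh(x,x')=\tau(x)$ and $th(x,x')=\tau(x')$, such that
$$X\times_VX\to X\times_{V_0,s}\cH,\qquad(x,x')\mapsto(x,h(x,x'))$$
is an isomorphism.
\end{proposition}

Let $S'=\tk[V_{\geq0}]$. All weights of $S'$ are sums of negative roots, and its zero weight space is $P$, embedded by means of the projection. Consider the $B$-algebra $A'=S'\otimes_SA=\oplus_wS'a_w$. Since the $a_w$ have weight $0$, all weights of $A'$ are sums of negative roots, and the subalgebra $A'^T$ equals $\oplus_wPa_w$. As $U$ can only raise weights, it acts trivially on $A'^T$. By comparing bases we see that the homomorphisms
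$$S'\otimes_PA'^T\to A',\qquad A'^T\to\tk[V_0]\otimes_SA=D$$
are bijective. This proves (i). The functions on $X$ that come from $V_0$ are $T$-invariant, so under the isomorphism (i) the map $\tau$ on $X$ corresponds to the map $t$ on $\cH$.

Applying $G\times^B-$ to (i), we get a $G$-equivariant isomorphism $Y\times_VX\cong Y\times_{V_0,s}\cH$ over $Y$. Since $A$ is free over $S$ and $D$ is free over $P$, the algebras of functions on the two sides are $A\otimes_SA$ and $A\otimes_PD$. This proves (ii).

\subsection{}\label{ssec-gpd}
We have $A^G=S'^B=P$. Let $X^{[n]}$ be the fibre product of $n+1$ copies of $X$ over $V$. Let $\cH^{[0]}=V_0$, and for $n\geq1$ let $\cH^{[n]}$ be the scheme of tuples $(h_1,\dots,h_n)$ in $\cH$ with $t(h_i)=s(h_{i+1})$. By Proposition \ref{prop-key}(ii) and induction, the map
$$(x_0,\dots,x_n)\mapsto(x_0,h(x_0,x_1),\dots,h(x_{n-1},x_n))$$
is an isomorphism $X^{[n]}\cong X\times_{V_0}\cH^{[n]}$. The algebra $\tk[\cH^{[n]}]$ is a free $P$-module of finite rank. Hence

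\claim{a}{as a $G$-module $\tk[X^{[n]}]$ is a finite direct sum of copies of $A$, and $\tk[X^{[n]}]^G=\tk[\cH^{[n]}]$.}

The equivalence relation $X^{[1]}\rightrightarrows X$ is a groupoid, and its unit, inverse and composition are $G$-equivariant. By (a) they induce morphisms $V_0\to\cH$, $\cH\to\cH$ and $\cH^{[2]}\to\cH$. These satisfy the groupoid axioms, because the maps $X^{[n]}\to\cH^{[n]}$ are faithfully flat by \ref{ssec-free}(b). Thus

\claim{b}{$s,t:\cH\rightrightarrows V_0$ is a groupoid, and $(\tau,h)$ is a morphism of groupoids.}

The inverse interchanges $s$ and $t$, so $t$ is also finite and flat of degree $|W|$. We define $\Gamma_v=s^{-1}(v)\cap t^{-1}(v)$, a finite group scheme.

\subsection{}\label{ssec-ci}
Fix an element $e\in V_1$ whose component along each simple root is nonzero. We show that

\claim{a}{$\pi^{-1}(e)$ has only one point, and $Y\to X$ is an isomorphism over a neighbourhood of $e$ in $V$;}

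\claim{b}{$A$ is the quotient of a graded polynomial ring by a regular sequence.}

Suppose that $e\in uwV_{\geq0}$ with $u\in U$ and $w\in W$. The component of $u^{-1}e$ in $V_1$ is $e$. So $w^{-1}\alpha>0$ for all simple roots $\alpha$, and $w=1$. By the Bruhat decomposition, $\pi^{-1}(e)$ is one point. Hence $\pi$ is finite over a neighbourhood of $e$, and (a) follows.

By (a), the fibre of $X\to V$ at $e$ is a finite subscheme of the smooth variety $Y$ defined by $\dim Y$ equations. So it is a complete intersection. The points $e$ and $0$ of $V_{\geq0}$ have the same projection to $V_0$. By Proposition \ref{prop-key}(i), the fibres of $X\to V$ at $e$ and at $0$ are therefore isomorphic. Thus $A/S_+A$ is a complete intersection, where $S_+$ is the ideal of $0$ in $S$. The ideal $S_+A$ is generated by an $A$-regular sequence, so the local ring of $X$ at its vertex is a complete intersection. As $A$ is positively graded, this gives (b).

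\section{Proof of Theorems \ref{thm1}, \ref{thm2} and \ref{thm3}}

\subsection{}\label{ssec-stack}
We begin with Theorem \ref{thm2}. The quotient $\LC$ of $V_0$ by the finite flat groupoid $\cH$ is an algebraic stack, and $V_0\to\LC$ is finite and faithfully flat. Regularity descends along faithfully flat maps, so $\LC$ is smooth. The variety $V$ is the quotient of $X$ by $X^{[1]}$. Hence \ref{ssec-gpd}(b) gives a $G$-invariant morphism $\chi:V\to\LC$. Proposition \ref{prop-key}(ii) says that the morphism of groupoids is cartesian, so $V\times_\LC V_0=X$ by descent. Part (i) now follows from \ref{ssec-free}(b).

The morphism $\chi$ is smooth at $x$ if and only if $\tau:X\to V_0$ is smooth at the points above $x$. If $\pi^{-1}(x)$ is finite, then $Y=X$ near these points and $\tau$ is smooth there.

Conversely, assume that $\chi$ is smooth at $x$. Choose an affine neighbourhood of $x$ whose inverse image $X'\subset X$ is smooth and has trivial canonical bundle, and let $Y'\subset Y$ be its inverse image. Since $\det\cE\cong\omega_\cB$, the canonical bundle of $Y$ is trivial by adjunction. So the Jacobian of $Y'\to X'$ is an element of $\tk[Y']=\tk[X']$. The proper birational map $Y'\to X'$ is an isomorphism outside a subset of $X'$ of codimension at least $2$, so the Jacobian is a unit. Thus $Y'\to X'$ is \'etale and $\pi^{-1}(x)$ is finite. This proves (ii).

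By \ref{ssec-free}(a) we have $H^i(G,A)=H^i(B,S')$. This is zero for $i>0$, since no weight of $S'$ has positive height (see \cite[II.4.10]{J1}). By faithful flatness the complex
$$0\to S\to\tk[X^{[0]}]\to\tk[X^{[1]}]\to\cdots$$
is exact, and by \ref{ssec-gpd}(a) it is a $G$-acyclic resolution of $S$. So $H^*(G,S)$ is the cohomology of the complex $\tk[\cH^{[\bullet]}]$, which is $H^*(\LC,\cO)$. In degree $0$ this says that

\claim{a}{restriction to $V_0$ identifies $S^G$ with $\{f\in P\mid s^*f=t^*f\}$.}

If $\Gamma$ is trivial, then $s^*P$ and $t^*P$ generate $D$, by the graded Nakayama lemma. Then $\cH$ is a finite flat equivalence relation, and $\LC=\Spec S^G$ by (a) and \cite[V.4.1]{SGA}. A smooth positively graded algebra is a polynomial ring. This completes the proof of Theorem \ref{thm2}.

\subsection{}\label{ssec-tors}
We now prove Theorem \ref{thm1}. Since $X_v$ is reduced, the finite map $X_v\to V$ factors through a surjection onto $\cN_v$. Hence $\dim\cN_v=2\nu$. Restricting Proposition \ref{prop-key}(ii) to the fibre over $(v,v)\in V_0\times V_0$, we get
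$$X_v\times_{\cN_v}X_v\cong X_v\times\Gamma_v.$$
So every closed fibre of $X_v\to\cN_v$ is isomorphic to $\Gamma_v$. A coherent sheaf of constant fibre dimension on a reduced variety is locally free. Therefore

\claim{a}{$X_v\to\cN_v$ is finite and faithfully flat, and it is a $\Gamma_v$-torsor.}

The algebra $\tk[\Gamma]$ is graded and is $\tk$ in degree $0$, so $\Gamma$ is infinitesimal. The map $Y_0\to X_0$ is birational by \ref{ssec-ci}(a). Together with \ref{ssec-free}(b), this proves (iii).

The variety $X_v$ is normal. It is a local complete intersection by \ref{ssec-ci}(b) and \ref{ssec-free}(b). Both properties descend along a flat local homomorphism of noetherian local rings; for the second this is a theorem of Avramov \cite{Av}. So by (a), $\cN_v$ is a normal local complete intersection. The ideal of $\cN$ is homogeneous and is generated by $r$ elements locally at $0$. Hence it is generated by $r$ homogeneous elements. This proves (i).

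By (a), $\tk[\cN_v]$ is a direct summand of $\tk[X_v]=R\Gamma(Y_v,\cO)$. By Grothendieck duality the trace map $\pi_*\omega_{Y_v}\to\omega_{\cN_v}$ is surjective. Let $f:Z\to\cN_v$ be proper and birational with $Z$ normal. Choose a normal variety $Z'$, proper and birational over $Y_v$, whose map to $\cN_v$ factors through $Z$. As $Y_v$ is smooth, the trace map from $Z'$ to $Y_v$ is an isomorphism. So the trace map from $Z'$ to $\cN_v$ is surjective. It factors through the inclusion $f_*\omega_Z\subset\omega_{\cN_v}$, which is therefore an equality. Thus $\cN_v$ has pseudo-rational singularities.

Since $\pi$ is surjective, the $\cN_v$ cover $V$. Since $A^G=P$, each element of $S^G$ is constant on $\cN_v$. Suppose that $v,v'\in V_0$ have the same image in $\Spec S^G$. The invariant functions of a finite flat groupoid on an affine scheme separate its orbits (see \cite[V.4.1]{SGA}). So by \ref{ssec-stack}(a) there is a point of $\cH$ with source $v$ and target $v'$. Proposition \ref{prop-key}(ii) then shows that $\cN_v\subset\cN_{v'}$, and equality holds by symmetry. Thus the $\cN_v$ are the reduced fibres of $V\to\Spec S^G$, and (ii) is proved.

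\subsection{}\label{ssec-Z}
For the rest of this section $V$ is $\Lg$ or $\Lg^*$. We use the split forms of $G$ and $V$ over $\bZ$, and we indicate integral forms by a subscript. By \ref{ssec-free} and cohomology and base change, $H^j(\cB_\bZ,\Lambda^i\cE)$ vanishes for $j\neq i$ and is free, with trivial action of $T$, for $j=i$. So the freeness and flatness statements of \ref{ssec-free} and the constructions of \ref{ssec-key} and \ref{ssec-gpd} hold over $\bZ$, with the same proofs. They are compatible with base change to $\tk$.

Over the regular semisimple locus in characteristic $0$, the map $\pi$ is a Galois covering with group $W$. Its fibre at a point $v\in V_0$ of this locus consists of the points $(wB,v)\in\cB\times V$. Evaluation at these points gives an injection
$$D_\bZ\subset\mathrm{Map}(W,P_\bZ),\qquad(s^*f)(w)=f,\quad(t^*f)(w)=w(f).$$
Put $\Delta=\prod_{\alpha>0}\alpha'$. For maps $a,b$ from $W$ to the fraction field of $P_\bZ$ and a simple root $\alpha$, put
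$$(\partial_\alpha a)(w)=\frac{a(w)-a(ws_\alpha)}{w(\alpha')},\qquad\langle a,b\rangle=\sum_{w\in W}\frac{a(w)b(w)}{w(\Delta)}.$$
We show that

\claim{a}{$D_\bZ$ is stable under each $\partial_\alpha$, and $\langle\,,\rangle$ is a perfect $P_\bZ$-valued pairing on $D_\bZ$.}

We use the following standard fact. Let $f:Z'\to Z$ be a proper, generically \'etale morphism of integral schemes smooth over $\bZ$, whose Jacobian ideal is generated by a function $j$. Outside a closed subset of $Z$ of codimension at least $2$, the map $f$ is finite and flat, and its different is the Jacobian ideal. So $(a,b)\mapsto\Tr(ab/j)$ is a perfect $\cO_Z$-valued pairing on $f_*\cO_{Z'}$ outside that subset.

A Chevalley generator of weight $-\alpha$ sends $v\in V_0$ to $\pm\alpha'(v)$ times a generator of the weight space $V^{-\alpha}$. The Jacobian of $\pi$ at $[1,x]$ is the determinant of the map $\Lg/\Lb\to V/V_{\geq0}$, $y\mapsto yx$. This map is triangular with diagonal entries $\pm\alpha'(x_0)$. By equivariance, the Jacobian ideal of $\pi$ is generated by $\tau^*\Delta$. Hence $\Tr(ab/\tau^*\Delta)$ is a pairing on the free $S_\bZ$-module $A_\bZ$ which is regular and perfect in codimension $1$, and so everywhere. Restricting it to $V_0$ gives the second assertion of (a).

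In the same way, for $\alpha$ simple, the Jacobian ideal of
$$Y\to G\times^{P_\alpha}(V_{\geq0}\oplus V^{-\alpha})$$
is generated by $\tau^*\alpha'$. Generically this map is the quotient by $s_\alpha$. So $(a-s_\alpha a)/\tau^*\alpha'=\Tr(a/\tau^*\alpha')$ lies in $A_\bZ$ for every $a\in A_\bZ$. Restricting to $V_0$ gives the first assertion of (a).

Let $D'=H^*_{T'}(\cB',\bZ)$, embedded in $\mathrm{Map}(W,P_\bZ)$ by restriction to the fixed points. Integration over the Schubert varieties gives a basis of the $P_\bZ$-dual of the free module $D'$. Up to sign, these functionals are
$$a\mapsto(\partial_{\alpha_1}\cdots\partial_{\alpha_m}a)(1),$$
for one reduced expression $s_{\alpha_1}\cdots s_{\alpha_m}$ of each element of $W$ (see \cite{KK,Ar}). By (a) they map $D_\bZ$ into $P_\bZ$, so $D_\bZ\subset D'$. By the localization formula, $\langle\,,\rangle$ is $P_\bZ$-valued on $D'$. As it is perfect on $D_\bZ$, we conclude that

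\claim{b}{$D_\bZ=H^*_{T'}(\cB',\bZ)$.}

\subsection{}
We prove Theorem \ref{thm3}. Under \ref{ssec-Z}(b), $s^*$ is the structure map from the equivariant cohomology of a point and $t^*$ is given by equivariant first Chern classes. Hence $\tk[s^{-1}(0)]=H^*(\cB',\tk)$, and (i) follows from \ref{ssec-top}.

Let $I\subset S$ be the ideal of $\cN$ and $\bar I$ its image in $P$. By \ref{ssec-tors}(a), the graded module $\tk[X_0]$ is free over $S/I$. So $P\otimes_S\tk[X_0]=\tk[t^{-1}(0)]$ is a nonzero free module over $P/\bar I$, and $\bar I$ is the kernel of $s^*:P\to\tk[t^{-1}(0)]$. Using the inverse of $\cH$, we see that $\bar I$ is also the kernel of $t^*:P\to\tk[s^{-1}(0)]$. This kernel is $J$. Now $I$ is generated by $r$ elements, while $J$ has finite codimension and so needs at least $r$ generators. Hence the surjection $I/S_+I\to J/P_+J$ is bijective, and (ii) follows.

The functionals in \ref{ssec-Z} separate the elements of $D$. Their values on $t^*f-s^*f$ are $0$ for $m=0$ and $\partial_{\alpha_1}\cdots\partial_{\alpha_m}f$ for $m>0$. So (iii) follows from \ref{ssec-stack}(a).

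The algebra $D_\bZ\otimes\mathbb{Q}$ is generated by the images of $s^*$ and $t^*$, and the schemes $\cH^{[n]}_\bZ$ are flat over $\bZ$. So the groupoid structure is determined by the triple $(D_\bZ,s^*,t^*)$. By \ref{ssec-Z}(b) this triple depends only on $G'$. This proves (iv).

\section{Proof of Theorem \ref{thm4}}

\subsection{}
By \cite{KLT} it remains to show that, for $p$ bad and $V=\Lg$ or $\Lg^*$, the variety $Y_0$ is not Frobenius split. This variety does not change when $G$ is replaced by its adjoint group, and a factor of a Frobenius split product is Frobenius split. So we assume that $G$ is simple and adjoint. Let $e$ be as in \ref{ssec-ci}.

\subsection{}\label{ssec-form}
We show that

\claim{a}{if $\Ln e\neq V_{\geq2}$, then $Y_0$ is not Frobenius split.}

Let $V^\circ\subset V_{\geq1}$ be the open set where all components along simple roots are nonzero, and let $Y^\circ=G\times^BV^\circ$. The hyperplane of $V_{\geq1}$ on which the component along $\alpha$ vanishes is $P_\alpha$-stable. So the image of $Y_0\setminus Y^\circ$ in $X_0$ has codimension at least $2$. As $X_0$ is normal, $\tk[Y^\circ]=\tk[Y_0]$. In particular $\tk[Y^\circ]$ is zero in negative degrees.

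Let $\Ln_i$ be the part of $\Ln$ of height $i$. Let $m\geq2$ be minimal with $\Ln_{m-1}e\neq V_m$, and let $\lambda$ be a nonzero linear form on $V_m$ that vanishes on $\Ln_{m-1}e$. By minimality, the orbit map $U\to e+V_{\geq2}/V_{\geq m}$ has surjective differential. Orbits of $U$ on affine varieties are closed, so this map is smooth and surjective, and the stabilizer $K\subset U$ is smooth. The torus $T$ acts simply transitively on $V^\circ/V_{\geq2}$. Hence
$$Y^\circ=G\times^K(e+V_{\geq m}).$$

Consider the function $\phi(g,e+x)=\lambda(x_m)$ on $G\times(e+V_{\geq m})$. The action of $u\in K$ changes it by $c(u)=\lambda((ue)_m)$, and $c$ is a homomorphism from $K$ to the additive group. Its differential at $1$ is $y\mapsto\lambda(y_{m-1}e)=0$, so $dc=0$ on $K$. Therefore $d\phi$ descends to a nonzero $1$-form $\eta$ on $Y^\circ$. Since $K$ is smooth, the $K$-torsor over $Y^\circ$ has sections \'etale locally, and so $\eta$ is \'etale locally exact. Thus $\eta$ is a section of the coherent subsheaf $d(F_*\cO)\subset F_*\Omega^1$.

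Let $\gamma$ be the cocharacter of $T$ that acts on $V_i$ with weight $i$. Multiplication by $a\in\tk^*$ on $Y^\circ$ lifts to the map
$$(g,e+x)\mapsto(g\gamma(a),\,e+a\gamma(a)^{-1}x),$$
which multiplies $\phi$ by $a^{1-m}$. So $\eta$ is homogeneous of degree $1-m<0$.

If $Y_0$ were Frobenius split, the sequence $0\to\cO\to F_*\cO\to d(F_*\cO)\to0$ would split on $Y^\circ$. Then $\eta=df$ for some $f\in\tk[Y^\circ]$. This is impossible, because $f$ has no components of negative degree. This proves (a).

\subsection{}
For $V=\Lg$, Springer has shown that $[\Ln,e]\neq\oplus_{i\geq2}\Ln_i$ when $p$ is bad (see \cite[\S2]{Sp}). So in this case the proof is complete.

Now let $V=\Lg^*$. Then $G'$ is simply connected. Assume that $p$ is a torsion prime of $G'$. By \ref{ssec-ci}(a), \ref{ssec-tors}(a) and Theorem \ref{thm3}(i), the fibre of $Y_0\to V$ at $e$ is isomorphic to $\Gamma$ and is not reduced. Its tangent space is $\{y\in\Lg/\Lb\mid ye\in V_{\geq1}\}$. We have $V_{\geq1}=(\Lg/\Lb)^*$, and $(ye)(z)=-(ze)(y)$ for $y,z\in\Lg$. So this tangent space is the annihilator of $\Lb e$, and hence $\Lb e\neq V_{\geq1}$. Since $G$ is adjoint, $\Lt e=V_1$. Thus $\Ln e\neq V_{\geq2}$, and \ref{ssec-form}(a) applies.

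\subsection{}\label{ssec-st}
By the list of torsion primes (see \cite{D}), two cases with $V=\Lg^*$ remain: $G$ of type $B_n$ ($n\geq2$) with $p=2$, and $G$ of type $G_2$ with $p=3$. In both $\Gamma$ is trivial. By Theorem \ref{thm1}(iii), $\tk[T^*\cB]=\tk[\cN]$. So this algebra is generated by the symbols $\sigma(x)$ of the vector fields on $\cB$ given by the elements $x\in\Lg$.

Let $z_1,\dots,z_\nu$ be coordinates on a big cell of $\cB$, and let $\zeta_1,\dots,\zeta_\nu$ be the dual fibre coordinates on $T^*\cB$. The symplectic volume form trivializes the canonical bundle of $T^*\cB$. So every homomorphism $F_*\cO\to\cO$ on $T^*\cB$ has the form $a\mapsto\kappa(fa)$ with $f\in\tk[T^*\cB]$, where $\kappa$ is the Cartier map (see \cite[1.3]{BK}). If $f=\sum c_{ij}^pz^i\zeta^j$, with all exponents in $[0,p-1]$, then $\kappa(f)$ is the function $c_{ij}$ for which all exponents equal $p-1$. Put $d=(p-1)\nu$. If $\kappa(f)=1$, the same holds for the component of $f$ of degree $d$. It is therefore enough to show that

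\claim{a}{the constant $\kappa(\sigma(x_1)\cdots\sigma(x_d))$ is zero for all $x_1,\dots,x_d\in\Lg$.}

Choose a central extension $\tilde G$ of $G$ by a torus, with simply connected derived group, and lift the $x_i$ to its Lie algebra $\tilde\Lg$. Let $\cL$ be a $\tilde G$-equivariant line bundle on $\cB$ of degree $p-1$ on each curve $P_\alpha/B$, and let $\St=H^0(\cB,\cL)$ be the Steinberg module. Restriction to the Frobenius neighbourhood of the origin of the big cell is an isomorphism of $\tilde\Lg$-modules
$$\St\cong\tk[z_1,\dots,z_\nu]/(z_1^p,\dots,z_\nu^p),$$
once $\cL$ is trivialized on the cell (see \cite[II.3.18]{J1}). The product $x_1\cdots x_d$ acts by a differential operator which is a linear combination of terms $z^i\partial^j$ with $|j|\leq d$. Its terms with $|j|=d$ are given by $\sigma(x_1)\cdots\sigma(x_d)$. In one variable, the trace of $z^i\partial^j$ on $\tk[z]/(z^p)$ is $-1$ if $i=j=p-1$ and is $0$ otherwise. Hence
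$$\tr(x_1\cdots x_d,\St)=(-1)^\nu\kappa(\sigma(x_1)\cdots\sigma(x_d))^p.$$

Let $\psi\in\tk[\tilde G]$ be the trace function of $\St$. Let $\Lm$ be the ideal of the identity element and $\Lm^{[p]}$ the ideal generated by the $p$-th powers of its elements. The trace above is the value at $1$ of $x_1\cdots x_d\psi$, the $x_i$ acting as left invariant vector fields. So (a) follows from

\claim{b}{$\psi\in\Lm^{d+1}+\Lm^{[p]}$.}

The leading form $\psi_0$ of $\psi$ at $1$ is an invariant polynomial on $\tilde\Lg$. By Theorem \ref{thm3}(iii), such a polynomial is determined by its restriction to the Lie algebra of a maximal torus. In particular the restriction of $\psi_0$ is nonzero. On the torus, $\psi$ is a character multiplied by
$$\prod_{\alpha>0}(1+e^\alpha+\cdots+e^{(p-1)\alpha})=\prod_{\alpha>0}(e^\alpha-1)^{p-1}.$$
The differentials $\bar\alpha$ of the roots are nonzero on $\Lt$, as $G$ is adjoint. So $\psi_0$ has degree $d$ and restricts to $\prod_{\alpha>0}\bar\alpha^{p-1}$.

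In type $B_n$ with $p=2$, the long roots $\epsilon_i\pm\epsilon_j$ have the same differential. In type $G_2$ with $p=3$, the three positive long roots have the same differential up to sign. So in both cases the product of the $\bar\alpha$ over the positive long roots is $\theta^p$ for a polynomial $\theta$ of positive degree. Let $\theta'$ be the product over the positive short roots. The polynomials $\theta^{p-1}$ and $\theta'^{\,p-1}$ are $W$-invariant. Since $\bar\alpha\,\partial_\alpha=1-s_\alpha$ and $\bar\alpha\neq0$, they are killed by the $\partial_\alpha$. By Theorem \ref{thm3}(iii) they extend to invariants $f,f'$ on $\Lg$. Then $\psi_0$ is the pullback of $f^pf'$. This proves (b), and with it Theorem \ref{thm4}.

\section{Examples}

\subsection{}
Let $p=2$ and $G=SO(\bV)$, where $\bV$ has dimension $2N+1$ and carries a nondegenerate quadratic form $Q$ with bilinear form $\beta$. This case is excluded from the description of $\tk[\Lg^*]^G$ in \cite{KW}. As in \cite[2.4]{X}, identify $\Lg^*$ with the space of alternating forms on $\bV$, by $\xi\mapsto\beta_\xi$. For an alternating form $b$, let $\pf(b)\in\Lambda^{2N}\bV^*\cong\bV$ be the vector of its principal Pfaffians of size $2N$. Define invariants $f_i$ of degree $i$ by
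$$Q(\pf(\beta_\xi+z\beta))=\sum_if_i(\xi)z^{2N-i}.$$
Take a good basis $(e_i)_{i\in[-N,N]}$ as in \cite[2.5]{X}, and let $T$ be the diagonal torus. The functions $y_i=\beta_\xi(e_i,e_{-i})$, $i\in[1,N]$, are coordinates on $V_0$. For $\xi\in V_0$ we have $\pf(\beta_\xi+z\beta)=\prod_i(y_i+z)\,e_0$. So $f_{2i}$ restricts to the $i$-th elementary symmetric function of $y_1^2,\dots,y_N^2$.

Here $G'=Sp_{2N}(\mathbb{C})$. This group has no torsion primes, and these symmetric functions generate $J$. By Theorem \ref{thm3}, the ideal of $\cN_{\Lg^*}$ is generated by $f_2,f_4,\dots,f_{2N}$, and $T^*\cB\to\cN_{\Lg^*}$ is birational. By Theorem \ref{thm2}, $\tk[\Lg^*]$ is faithfully flat over $\tk[\Lg^*]^G=\tk[f_2,\dots,f_{2N}]$.

For $G=Sp(2N)$, $p=2$ and $V=\Lg^*$ we have instead $G'=SO_{2N+1}(\mathbb{C})$. By \cite{Ka} and Theorem \ref{thm3}, the equations of $\cN_{\Lg^*}$ then have degrees $1,2,\dots,N$, and $T^*\cB\to\cN_{\Lg^*}$ has degree $2^N$.

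\subsection{}
Let $G$ be of exceptional type. Take $V=\Lg$ with $G$ simply connected, or $V=\Lg^*$ with $G$ adjoint. The degrees of the generators of $J$ and the rings $\CH^*(G')\otimes\tk$ are listed in \cite{Ka}. At the torsion primes, Theorem \ref{thm3} gives the following.
$$\begin{array}{c|c|l|c}
\text{type}&p&\text{degrees of the equations of }\cN&|\Gamma|\\\hline
G_2&2&2,3&2\\
F_4&2&2,3,8,12&2\\
F_4&3&2,4,6,8&3\\
E_6&2&2,3,5,8,9,12&2\\
E_6&3&2,4,5,6,8,9&3\\
E_7&2&2,3,5,8,9,12,14&8\\
E_7&3&2,4,6,8,10,14,18&3\\
E_8&2&2,3,5,8,9,12,14,15&128\\
E_8&3&2,4,8,10,14,18,20,24&9\\
E_8&5&2,6,8,12,14,18,20,24&5
\end{array}$$
In each row the product of the degrees is $|W|/|\Gamma|$.

The equations cannot in general be chosen invariant. Consider the last row, where $W$ acts faithfully on $V_0$. If the ideal of $\cN$ were generated by invariants, then $J$ would be generated by $W$-invariants, and so $\dim P/J\geq|W|$. But $\dim P/J=|W|/5$.

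\end{document}
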